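\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb E}
\newcommand\NN{\mathbb N}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}
\title{Amenable equivalence relations and the Erd\H{o}s sumset problem in non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Moreira, Richter and Robertson proved the Erd\H{o}s sumset conjecture for the integers and for amenable groups. We remove the amenability assumption: in any countably infinite group, a set of positive upper density with respect to a non-degenerate random walk contains the product of two infinite sets. We prove the same for density in the balls of a hyperbolic group, and show that there two factors cannot be improved to three. Both existence results come from one theorem on amenable equivalence relations.
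\end{abstract}

\section{Introduction}

\subsection{Product sets in sets of positive density}

Let $\Gamma$ be a countable group. For $B,C\subset\Gamma$ write $BC=\{bc:~b\in B,\ c\in C\}$.

\begin{defn}
A sequence $\{\zeta_n\}$ of measures on $\Gamma$ of bounded total mass is an {\em Erd\H{o}s sequence} if every $A\subset \Gamma$ with $\limsup_n\zeta_n(A)>0$ contains $BC$ for some infinite sets $B,C\subset\Gamma$.
\end{defn}

Erd\H{o}s conjectured that the uniform measures on $\{1,\dots,n\}\subset\ZZ$ have this property (see \cite{EG}). Sets of density greater than $1/2$ were treated in \cite{DGJLLM}. The conjecture was proved by Moreira, Richter and Robertson \cite{MRR}, who showed more generally that the uniform measures on any two-sided F\o lner sequence in an infinite amenable group form an Erd\H{o}s sequence. Host \cite{Ho} then gave a shorter proof for $\ZZ$. Kra, Moreira, Richter and Robertson found sums of any finite number of infinite sets \cite{KMRR1}, and shifted restricted sumsets \cite{KMRR2}, in every set of integers of positive density. The latter result was extended to a class of amenable groups in \cite{CM}. We refer to \cite{KMRR3} for a survey.

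These arguments depend on an invariant mean on the group, and they leave open whether the Erd\H{o}s conjecture holds for the natural densities on non-amenable groups. Other density problems have been studied in that setting. Examples are the Szemer\'edi-type theorem of Furstenberg and Glasner \cite{FG}, Bj\"orklund's work on products of large sets in measured groups \cite{Bj}, and the work of Bergelson and Rodr\'iguez-Mart\'in on product sets inside sets of returns \cite{BR}. As far as we know, the Erd\H{o}s problem for arbitrary sets of positive density has remained unsolved even in free groups.

The purpose of this paper is to solve it for the two standard notions of density. The first is available on every group.

\begin{thm}\label{thm:walk}
Let $\Gamma$ be a countably infinite group, and let $\kappa$ be a probability measure whose support generates $\Gamma$ as a semigroup. If $A\subset\Gamma$ and $\limsup_n\kappa^{*n}(A)>0$, then $A$ contains $BC$ for some infinite sets $B,C\subset\Gamma$.
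\end{thm}

No symmetry, moment or entropy condition is placed on $\kappa$. Passing to a countably infinite subgroup, we obtain the following consequence. For groups with an infinite amenable subgroup it already follows from \cite{MRR}.

\begin{cor}
In every finite partition of an infinite group, some cell contains the product of two infinite sets.
\end{cor}

The second notion of density is geometric. When $\Gamma$ acts by isometries on a metric space with base point $o$, put $|g|=d(o,go)$ and $\Gamma_r=\{g:~|g|\le r\}$.

\begin{thm}\label{thm:hyp}
Let $\Gamma$ act properly by isometries on a proper geodesic Gromov hyperbolic space $H$. Assume one of the following:
\begin{enumerate}
\item the action is cocompact and $\Gamma$ is not virtually cyclic;
\item $H$ is a rank one symmetric space of non-compact type and the action has finite covolume.
\end{enumerate}
If $A\subset \Gamma$ and $\limsup_{r\to\infty}|A\cap\Gamma_r|/|\Gamma_r|>0$, then $A$ contains $BC$ for some infinite sets $B,C\subset\Gamma$.
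\end{thm}

This covers every word metric on every non-elementary hyperbolic group, and also the norm balls in $SL_2(\ZZ)$. The next result marks its limits. The first part contrasts with the theorem of \cite{KMRR1} for $\ZZ$. It also shows that the sets in Theorem \ref{thm:hyp} cannot be found by restricting to a coset of an amenable subgroup.

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item For every $\epsilon>0$, a free group of finite rank at least $2$ with its standard word metric has a subset of upper density greater than $1-\epsilon$ in balls which contains no product of three infinite sets. This subset has finite intersection with every coset of every cyclic subgroup.
\item For a suitable word metric, the group $(\ZZ/2\ZZ)\wr\ZZ$ has a subset of positive upper density in balls which contains no product of two infinite sets.
\end{enumerate}
\end{prop}

We do not know whether three factors can be obtained in Theorem \ref{thm:walk}.

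\subsection{From F\o lner sequences to amenable equivalence relations}

We now describe the argument and indicate where its ingredients come from.

\subsubsection{Averages obtained from cocycles}
Our starting point is the method of Bowen and Nevo \cite{BN1}. They observed that natural averages on a non-amenable group $\Gamma$ are images of F\o lner averages on an amenable probability-measure-preserving (pmp) equivalence relation $\cR$ under a cocycle $\alpha:\cR\to\Gamma$, and they used this to prove ergodic theorems. We use it to transfer a combinatorial statement. If $x_i,y,z_j$ lie in one class of $\cR$, then
$$\alpha(x_i,y)\,\alpha(y,z_j)=\alpha(x_i,z_j).$$
A complete bipartite subgraph of the graph $\alpha^{-1}(A)\subset\cR$ therefore yields a product set in $A$. Theorem \ref{thm:general} provides infinite complete bipartite subgraphs in every subset of $\cR$ of positive density. The weak mixing hypothesis of \cite{BN1} is not needed. Instead, the averages must be asymptotically invariant in both variables.

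\subsubsection{Two orders of limits}
We choose $x_1,z_1,x_2,z_2,\dots$ in turn. We must then control the pair $(x,z)$ both when $z$ is much farther from $y$ than $x$ is, and in the opposite case. The same two orders appear in the ultrafilter formulation of the problem in \cite{MRR}. They give two limiting edge densities $U$ and $V$, and the main step is to prove that $\int UV>0$. In \cite{MRR} the two orders are linked by almost periodic functions on the group. Here that role is played by positive definite kernels on the classes of $\cR$.

\subsubsection{Choosing the relation}
For random walks we use the shift relation with its product cocycle. For hyperbolic spaces we use a finite-measure part of the Maharam extension of the boundary action. Both relations are taken from \cite{BN1}, and our counting estimates on the second are in the spirit of \cite{BN2}. To handle arbitrary word metrics, we replace the uniform measures on horospherical balls by Lipschitz weights.

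\medskip
{\bf Organization}. In \S\ref{sec:mer} we attach a limiting probability space to a F\o lner family on an equivalence relation. In \S\ref{sec:construct} we state and prove the general result, Theorem \ref{thm:general}. In \S\ref{sec:example} we deduce Theorems \ref{thm:walk} and \ref{thm:hyp} and prove Proposition \ref{prop:sharp}.

\section{Measured equivalence relations and their means}\label{sec:mer}

Let $(X,\mu)$ be a standard probability space and $\cR\subset X\times X$ a pmp Borel equivalence relation with countable classes. Thus $\cR$ carries a $\sigma$-finite measure $M$ given by
$$\int F\,dM=\int\sum_zF(x,z)\,d\mu(x)=\int\sum_xF(x,z)\,d\mu(z),$$
where sums run over the relevant equivalence class. The full group $[\cR]$ consists of the Borel automorphisms of $X$ with graph in $\cR$. By \cite{FM}, $\cR$ is the union of the graphs of the elements of a countable subgroup $\Lambda<[\cR]$. We discard invariant null sets whenever convenient.

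\subsection{Two-sided F\o lner families}

\begin{defn}\label{defn:folner}
A sequence of Borel functions $\omega_n:\cR\to[0,\infty)$ is a {\em two-sided F\o lner family} if
\begin{enumerate}
\item the sums $\sum_z\omega_n(x,z)$ and $\sum_z\omega_n(z,x)$ are bounded uniformly in $n$ and $x$;
\item for $M$-a.e. $(x,x')\in\cR$,
$$\lim_{n\to\infty}\sum_z\Big(|\omega_n(x,z)-\omega_n(x',z)|+|\omega_n(z,x)-\omega_n(z,x')|\Big)=0.$$
\end{enumerate}
\end{defn}

This is a two-sided form of Reiter's condition for amenability of $\cR$. It is unchanged when the two variables are exchanged, so each statement below has a mirror image with the same proof.

\subsection{The limiting mean}\label{sec:mean}

Fix a two-sided F\o lner family and a non-principal ultrafilter on $\NN$, and write $\Lim$ for limits along the ultrafilter. For $F$ in the complex algebra $L^\infty(\cR)=L^\infty(\cR,M)$, put $m(F)=\Lim_n\int F\omega_n\,dM$ and
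$$\EE_\ell F=\Lim_n\sum_z\omega_n(\cdot,z)F(\cdot,z),\qquad \EE_rF=\Lim_n\sum_x\omega_n(x,\cdot)F(x,\cdot).$$
The last two are weak* limits in $L^\infty(X)$. For $a\in L^\infty(X)$ let $a^\ell(x,z)=a(x)$ and $a^r(x,z)=a(z)$. Then
\begin{equation}\label{eq:cond}
m(a^\ell F)=\int a\,\EE_\ell F\,d\mu,\qquad m(a^rF)=\int a\,\EE_rF\,d\mu.
\end{equation}

For $\gamma\in[\cR]$ let $L_\gamma F(x,z)=F(\gamma x,z)$ and $R_\gamma F(x,z)=F(x,\gamma z)$. Since $\gamma$ preserves $\mu$,
$$\int (L_\gamma F-F)\,\omega_n\,dM=\int\sum_zF(\gamma x,z)\big(\omega_n(x,z)-\omega_n(\gamma x,z)\big)\,d\mu(x).$$
This tends to $0$ by bounded convergence. Together with \eqref{eq:cond} and the mirror statement, it gives
\begin{equation}\label{eq:inv}
m\circ L_\gamma=m\circ R_\gamma=m,\qquad \EE_\ell L_\gamma F=(\EE_\ell F)\circ\gamma,\qquad \EE_rR_\gamma F=(\EE_rF)\circ\gamma.
\end{equation}

We call the family {\em normalized} if $\EE_\ell1=\EE_r1=1$.

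\begin{lem}\label{lem:norm}
Let $\cE\subset\cR$ be Borel with $m(1_\cE)>0$. There are an invariant Borel set $X'$ of positive measure and a normalized two-sided F\o lner family $\{\omega_n'\}$ on the restriction of $\cR$ to $X'$, such that $\omega'_n$ is at most a fixed multiple of $\omega_n$ and the new mean of $1_\cE$ is positive.
\end{lem}

\begin{proof}
The functions $\EE_\ell1$ and $\EE_r1$ are $\cR$-invariant by \eqref{eq:inv}. For invariant $a$ we have $a^\ell=a^r$, so by \eqref{eq:cond} they are equal. Denote this bounded function by $u$. Fix $0<\epsilon<m(1_\cE)$ and let $X'=\{u\ge\epsilon\}$. The pairs outside $X'\times X'$ have mean $\int_{X\setminus X'}u\,d\mu\le\epsilon$, so $\cE\cap(X'\times X')$ has positive mean. Give $X'$ the normalized restriction of $\mu$ and put $\omega'_n=\omega_n/u^\ell$.
\end{proof}

For the rest of this section the family is assumed to be normalized. Write $L^\infty(\cR)=C(Y)$, where the Gelfand spectrum $Y$ is compact and totally disconnected. Then $m$ is a Radon probability measure on $Y$. Put
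$$\cN=L^\infty(Y,m),\qquad \|F\|_1=m(|F|).$$
Every element of $L^\infty(\cR)$ determines an element of $\cN$, and these elements are $\|\cdot\|_1$-dense. The maps $L_\gamma$ and $R_\gamma$ come from $m$-preserving homeomorphisms of $Y$, so they act on $\cN$.

For $F\in\cN$ we have $|m(a^\ell F)|\le\|F\|_\infty\int|a|\,d\mu$, and likewise for $a^r$. Hence \eqref{eq:cond} defines positive unital maps $\EE_\ell,\EE_r:\cN\to L^\infty(X)$. They satisfy \eqref{eq:inv}, as well as $\EE_\ell(a^\ell F)=a\,\EE_\ell F$ and $\EE_r(a^rF)=a\,\EE_rF$.

\subsection{Correlations and positive definite kernels}

For $f,\phi,\psi\in\cN$ define elements $[f,\psi]_\ell$ and $[f,\phi]_r$ of $L^\infty(\cR)$ by requiring that, for each $\gamma\in[\cR]$ and a.e. $y$,
\begin{equation}\label{eq:bracket}
[f,\psi]_\ell(\gamma y,y)=\EE_\ell(L_\gamma f\cdot\psi)(y),\qquad [f,\phi]_r(y,\gamma y)=\EE_r(R_\gamma f\cdot\phi)(y).
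\end{equation}
Informally, $[f,\psi]_\ell(x,y)$ is the average of $f(x,z)\psi(y,z)$ over distant points $z$. The definition is consistent. Indeed, if $\gamma=\gamma'$ on a set $D$, then $(1_D)^\ell L_\gamma f=(1_D)^\ell L_{\gamma'}f$ for $f\in L^\infty(\cR)$, and by density for $f\in\cN$.

Applying \eqref{eq:bracket} to $\gamma\gamma'^{-1}$ at the point $\gamma'y$ and using \eqref{eq:inv}, we get
\begin{equation}\label{eq:two}
[f,\psi]_\ell(\gamma y,\gamma'y)=\EE_\ell(L_\gamma f\cdot L_{\gamma'}\psi)(y).
\end{equation}
The bracket is bilinear and positive, and
\begin{equation}\label{eq:one}
[f,1]_\ell=(\EE_\ell f)^\ell,\qquad [1,\psi]_\ell=(\EE_\ell\psi)^r.
\end{equation}
It follows that $|[f,\psi]_\ell|\le\|f\|_\infty\|\psi\|_\infty$ and
\begin{equation}\label{eq:cont}
\big\|[f,\psi]_\ell\big\|_1\le\min\big(\|f\|_1\|\psi\|_\infty,\ \|f\|_\infty\|\psi\|_1\big).
\end{equation}

\begin{defn}
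A function $h\in L^\infty(\cR)$ is {\em positive definite} if its restriction to almost every class is a positive semidefinite kernel. We denote by $\cK$ the linear span of the positive definite functions.
\end{defn}

\begin{lem}\label{lem:K}
The space $\cK$ is an algebra, closed under complex conjugation and under all $L_\gamma$ and $R_\gamma$. It contains $a^\ell$ and $a^r$ for $a\in L^\infty(X)$, and it contains $[f,\psi]_\ell$ and $[f,\phi]_r$ for $f,\phi,\psi\in\cN$.
\end{lem}

\begin{proof}
Products and conjugates of positive semidefinite kernels are positive semidefinite, so $\cK$ is an algebra closed under conjugation. For vectors $v_x,w_x$ in a Hilbert space we have
$$\langle v_x,w_z\rangle=\frac14\sum_{k=0}^3i^k\,\langle v_x+i^kw_x,\ v_z+i^kw_z\rangle,$$
and each inner product on the right is a positive semidefinite kernel in $(x,z)$. Taking the scalars $v_x=a(x)$ and $w_x=1$ shows that $a^\ell\in\cK$.

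If $h$ is positive definite, write $h(x,z)=\langle w_x,w_z\rangle$ on each class and take $v_x=w_{\gamma x}$. The four resulting kernels are linear combinations of $h$, $L_\gamma h$, $R_\gamma h$ and $L_\gamma R_\gamma h$, so they are bounded and measurable. Thus $L_\gamma h\in\cK$.

For $\gamma_1,\dots,\gamma_k\in\Lambda$ and scalars $t_j$ with rational real and imaginary parts, \eqref{eq:two} gives
$$\sum_{j,j'}t_j\overline{t_{j'}}\,[f,\bar f]_\ell(\gamma_jy,\gamma_{j'}y)=\EE_\ell\Big(\Big|\sum_jt_jL_{\gamma_j}f\Big|^2\Big)(y)\ge0\quad\text{a.e.}$$
So $[f,\bar f]_\ell$ is positive definite, and $[f,\psi]_\ell\in\cK$ by polarization. The remaining assertions are mirror images of these.
\end{proof}

Let $\cC$ be the $\sigma$-algebra on $Y$ generated by $\cK$, and let $\Pi:\cN\to\cN$ be the conditional expectation on $\cC$. By Lemma \ref{lem:K}, $\cK$ is dense in $L^1(Y,\cC,m)$, the $\sigma$-algebra $\cC$ is invariant under $L_\gamma$ and $R_\gamma$, and all $a^\ell,a^r$ are $\cC$-measurable. Consequently
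\begin{equation}\label{eq:Pi}
\Pi L_\gamma=L_\gamma\Pi,\qquad \Pi R_\gamma=R_\gamma\Pi,\qquad \EE_\ell\Pi=\EE_\ell,\qquad\EE_r\Pi=\EE_r.
\end{equation}

\section{Construction of product sets}\label{sec:construct}

\subsection{Statement of Theorem \ref{thm:general}}

A cocycle is a Borel map $\alpha:\cR\to\Gamma$ with $\alpha(x,y)\alpha(y,z)=\alpha(x,z)$.

\begin{thm}\label{thm:general}
Let $\{\omega_n\}$ be a two-sided F\o lner family on $(X,\mu,\cR)$ and let $\alpha:\cR\to\Gamma$ be a cocycle into a countable group. Define
$$\zeta_n(g)=\int_{\alpha^{-1}(g)}\omega_n\,dM,$$
and assume that $\zeta_n(g)\to0$ for every $g\in\Gamma$. Then the following hold.
\begin{enumerate}
\item Let $\cE\subset\cR$ be Borel with $\limsup_n\int_\cE\omega_n\,dM>0$. For $y$ in a set of positive measure, the class of $y$ contains sequences $(x_i)_{i\ge1}$ and $(z_j)_{j\ge1}$ such that $(x_i,z_j)\in\cE$ for all $i,j$, the elements $\alpha(x_i,y)$ are distinct, and the elements $\alpha(y,z_j)$ are distinct.
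\item $\{\zeta_n\}$ is an Erd\H{o}s sequence.
\end{enumerate}
\end{thm}

For example, let $\{F_n\}$ be a two-sided F\o lner sequence in an infinite amenable group. Take the orbit relation of a free pmp action, with $\alpha(gz,z)=g$ and $\omega_n=|F_n|^{-1}1_{F_n}\circ\alpha$. Then (2) is the theorem of \cite{MRR}, which is not used in our proof.

For the rest of this section fix $\cE$ as in (1), put $f=1_\cE$, and choose the ultrafilter so that $m(f)>0$. By Lemma \ref{lem:norm} we may assume that the family is normalized. This reduction preserves the hypothesis on $\zeta_n$.

\subsection{The two limiting densities}

For $\phi,\psi,h\in L^\infty(\cR)$ put
$$T_{n,k}(\phi,\psi,h)=\int\sum_{x,z}\omega_n(x,y)\phi(x,y)\;\omega_k(y,z)\psi(y,z)\;h(x,z)\,d\mu(y).$$
For $\phi,\psi,h\in\cN$ put
$$T(\phi,\psi,h)=m\big(\phi\,[h,\psi]_\ell\big),\qquad T'(\phi,\psi,h)=m\big(\psi\,[h,\phi]_r\big).$$
These are positive trilinear forms. By \eqref{eq:cont} and its mirror image, they are $\|\cdot\|_1$-continuous in each variable separately.

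\begin{lem}\label{lem:limits}
For $\phi,\psi,h\in L^\infty(\cR)$,
$$T(\phi,\psi,h)=\Lim_n\Lim_kT_{n,k}(\phi,\psi,h),\qquad T'(\phi,\psi,h)=\Lim_k\Lim_nT_{n,k}(\phi,\psi,h).$$
\end{lem}

\begin{proof}
The functions $H_k(x,y)=\sum_z\omega_k(y,z)\psi(y,z)h(x,z)$ are uniformly bounded on $\cR$. For $\gamma\in\Lambda$, the functions $y\mapsto H_k(\gamma y,y)$ have weak* limit $\EE_\ell(L_\gamma h\cdot\psi)$. Functions supported on finitely many graphs are dense in $L^1(\cR,M)$, so $\Lim_kH_k=[h,\psi]_\ell$ weak* in $L^\infty(\cR)$. Since $\omega_n\phi\in L^1(\cR,M)$,
$$\Lim_kT_{n,k}(\phi,\psi,h)=\int\omega_n\,\phi\,[h,\psi]_\ell\,dM.$$
Taking the limit in $n$ gives the first formula. The second is its mirror image.
\end{proof}

The next lemma rests on the double limit property of inner products, a classical case of Grothendieck's criterion \cite{Gr}.

\begin{lem}\label{lem:swap}
If $h\in\cN$ is $\cC$-measurable, then $T(\phi,\psi,h)=T'(\phi,\psi,h)$ for all $\phi,\psi\in\cN$.
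\end{lem}

\begin{proof}
By linearity and separate continuity we may assume that $\phi,\psi\in L^\infty(\cR)$ and that $h$ is positive definite. Consider the Borel functions $p$ on $\cR$ for which $\sum_x|p(x,y)|$ is essentially bounded in $y$. On this space the form
$$\langle p,q\rangle=\int\sum_{x,z}p(x,y)\,\overline{q(z,y)}\,h(x,z)\,d\mu(y)$$
is positive semidefinite. Dividing by null vectors and completing gives a Hilbert space. The vectors
$$p_n(x,y)=\omega_n(x,y)\phi(x,y),\qquad q_k(z,y)=\omega_k(y,z)\overline{\psi(y,z)}$$
are bounded in it, so they have weak limits $p$ and $q$ along the ultrafilter. As $T_{n,k}(\phi,\psi,h)=\langle p_n,q_k\rangle$, both iterated limits in Lemma \ref{lem:limits} equal $\langle p,q\rangle$.
\end{proof}

Every positive bilinear form on $C(Y)\times C(Y)$ is given by a unique Radon measure on $Y\times Y$. Indeed, it defines a positive functional on the locally constant functions, and these are dense in $C(Y\times Y)$. By \eqref{eq:one} and its mirror image, there is thus a Radon probability measure $m_2$ on $Y\times Y$ with
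\begin{equation}\label{eq:m2}
\int\phi\otimes\psi\,dm_2=\int\EE_r\phi\cdot\EE_\ell\psi\,d\mu=T(\phi,\psi,1)=T'(\phi,\psi,1).
\end{equation}
Since $0\le f\le1$, the measures given by $T(\cdot,\cdot,f)$ and $T'(\cdot,\cdot,f)$ are bounded above by $m_2$. Let $U,V:Y\times Y\to[0,1]$ be their densities, so that
\begin{equation}\label{eq:UV}
T(\phi,\psi,f)=\int(\phi\otimes\psi)\,U\,dm_2,\qquad T'(\phi,\psi,f)=\int(\phi\otimes\psi)\,V\,dm_2.
\end{equation}
Both marginals of $m_2$ equal $m$. By continuity, \eqref{eq:m2} and \eqref{eq:UV} therefore hold for all $\phi,\psi\in\cN$. From \eqref{eq:m2} we also see that for $a\in L^\infty(X)$,
\begin{equation}\label{eq:middle}
a^r\otimes1=1\otimes a^\ell\qquad m_2\text{-a.e.}
\end{equation}

The functions $U$ and $V$ need not be equal, but their supports always overlap.

\begin{prop}\label{prop:overlap}
$\int UV\,dm_2\ge m(f)^2$.
\end{prop}

\begin{proof}
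Let $\Pi_1$ be the conditional expectation in $L^2(m_2)$ on the $\sigma$-algebra generated by $\cC$ in the first coordinate and all Borel sets in the second. Define $\Pi_2$ with the coordinates exchanged. If $\chi\in\cN$ is $\cC$-measurable, then $\EE_r(\phi\chi)=\EE_r(\Pi\phi\cdot\chi)$ by \eqref{eq:Pi}, and likewise for $\EE_\ell$. So \eqref{eq:m2} gives
$$\Pi_1(\phi\otimes\psi)=\Pi\phi\otimes\psi,\qquad\Pi_2(\phi\otimes\psi)=\phi\otimes\Pi\psi.$$
The functions $\phi\otimes\psi$ span a dense subspace of $L^2(m_2)$. Hence $\Pi_1$ and $\Pi_2$ commute.

By Lemma \ref{lem:K}, $[f,\psi]_\ell$ is $\cC$-measurable, so $T(\phi,\psi,f)=T(\Pi\phi,\psi,f)$. This and its mirror image say that
$$\Pi_1U=U,\qquad\Pi_2V=V.$$

Now suppose $\phi$ and $\psi$ are $\cC$-measurable. By \eqref{eq:Pi}, for every $\gamma\in[\cR]$,
$$\EE_\ell(L_\gamma f\cdot\psi)=\EE_\ell\Pi(L_\gamma f\cdot\psi)=\EE_\ell(L_\gamma\Pi f\cdot\psi).$$
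So $[f,\psi]_\ell=[\Pi f,\psi]_\ell$, and similarly $[f,\phi]_r=[\Pi f,\phi]_r$. Lemma \ref{lem:swap} now gives
$$T(\phi,\psi,f)=T(\phi,\psi,\Pi f)=T'(\phi,\psi,\Pi f)=T'(\phi,\psi,f).$$
In other words, $\Pi_1\Pi_2U=\Pi_1\Pi_2V$. Therefore
$$\langle U,V\rangle=\langle\Pi_1U,\Pi_2V\rangle=\langle\Pi_1\Pi_2U,\Pi_1\Pi_2V\rangle=\|\Pi_1\Pi_2U\|_2^2\ge\Big(\int U\,dm_2\Big)^2.$$
Finally, $\int U\,dm_2=T(1,1,f)=m\big((\EE_\ell f)^\ell\big)=m(f)$ by \eqref{eq:one} and \eqref{eq:cond}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

For Borel sets $P,Q\subset\cR$ put
$$I(P,Q)=\int(1_P\otimes1_Q)\,UV\,dm_2.$$
In the construction, $P$ will be the set of remaining candidates for $(x_i,y)$, and $Q$ the set of remaining candidates for $(y,z_j)$. The next lemma lets us make one choice while keeping $I$ positive.

\begin{lem}\label{lem:step}
Suppose $I(P,Q)>0$.
\begin{enumerate}
\item There are $\gamma\in\Lambda$ and a Borel set $D\subset X$ of positive measure such that $(\gamma y,y)\in P$ for all $y\in D$, and for every Borel $D'\subset D$ of positive measure,
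$$I\big(P,\ \{(y,z)\in Q:~y\in D',\ (\gamma y,z)\in\cE\}\big)>0.$$
\item There are $\gamma\in\Lambda$ and a Borel set $D\subset X$ of positive measure such that $(y,\gamma y)\in Q$ for all $y\in D$, and for every Borel $D'\subset D$ of positive measure,
$$I\big(\{(x,y)\in P:~y\in D',\ (x,\gamma y)\in\cE\},\ Q\big)>0.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi\in\cN$ be the conditional expectation of $(1_P\otimes1_Q)UV$ on the second coordinate. Thus $0\le\psi\le1$ and
\begin{equation}\label{eq:psi}
m(\psi\chi)=\int(1_P\otimes1_Q\chi)\,UV\,dm_2\qquad\text{for all }\chi\in\cN.
\end{equation}
In particular $m(\psi)=I(P,Q)>0$. Since $V\le1$,
$$m\big(1_P\,[f,\psi]_\ell\big)=\int(1_P\otimes\psi)\,U\,dm_2\ge\int(1_P\otimes1_Q\psi)\,UV\,dm_2=m(\psi^2)>0.$$
So the non-negative function $1_P[f,\psi]_\ell$ is not the zero element of $L^\infty(\cR)$. Hence there are $\gamma\in\Lambda$ and a Borel set $D$ of positive measure on which $(\gamma y,y)\in P$ and $\EE_\ell(L_\gamma f\cdot\psi)(y)>0$.

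Take $\chi=(1_{D'})^\ell L_\gamma f$ in \eqref{eq:psi}. This shows that the quantity in (1) equals
$$\int_{D'}\EE_\ell(L_\gamma f\cdot\psi)\,d\mu>0.$$
Part (2) is the mirror image, with the roles of $U$ and $V$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The set of points $y$ having the property in (1) is analytic, and hence measurable. It is therefore enough to find one such point in any given conull Borel set $X_0$. Fix a Polish topology on $X$ inducing its Borel structure, and let $P_0=\cR\cap(X\times X_0)$ and $Q_0=\cR\cap(X_0\times X)$. By Proposition \ref{prop:overlap}, $I(P_0,Q_0)>0$.

We construct decreasing sequences of Borel sets $X_k,P_k,Q_k$, with $X_k$ compact and non-empty for $k\ge1$, such that
$$P_k\subset X\times X_k,\qquad Q_k\subset X_k\times X,\qquad I(P_k,Q_k)>0.$$

Let $k=2i-1$. Apply Lemma \ref{lem:step}(1) to $(P_{k-1},Q_{k-1})$, obtaining $\gamma_i$ and $D$. Then $D\subset X_{k-1}$. Choose a compact set $X_k\subset D$ of positive measure on which $\alpha(\gamma_iy,y)$ has a constant value $b_i$, and put
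\begin{align*}
P_k&=\{(x,y)\in P_{k-1}:~y\in X_k,\ \alpha(x,y)\ne b_i\},\\
Q_k&=\{(y,z)\in Q_{k-1}:~y\in X_k,\ (\gamma_iy,z)\in\cE\}.
\end{align*}
The lemma gives $I(P_{k-1},Q_k)>0$. The set $\alpha^{-1}(b_i)$ has mean $\Lim_n\zeta_n(b_i)=0$. This and \eqref{eq:middle} show that $I(P_k,Q_k)=I(P_{k-1},Q_k)$.

Let $k=2j$. In the same way, Lemma \ref{lem:step}(2) gives $\gamma'_j$ and a compact set $X_k\subset X_{k-1}$ of positive measure, on which $(y,\gamma'_jy)\in Q_{k-1}$ and $\alpha(y,\gamma_j'y)$ has a constant value $c_j$. We put
\begin{align*}
P_k&=\{(x,y)\in P_{k-1}:~y\in X_k,\ (x,\gamma_j'y)\in\cE\},\\
Q_k&=\{(y,z)\in Q_{k-1}:~y\in X_k,\ \alpha(y,z)\ne c_j\},
\end{align*}
and again $I(P_k,Q_k)>0$.

By compactness there is a point $y\in\bigcap_kX_k$. Put $x_i=\gamma_iy$ and $z_j=\gamma'_jy$, so that $(x_i,y)\in P_{2i-2}$ and $(y,z_j)\in Q_{2j-1}$. If $i\le j$, then $(y,z_j)\in Q_{2i-1}$, and so $(x_i,z_j)\in\cE$. If $i>j$, then $(x_i,y)\in P_{2j}$, and again $(x_i,z_j)\in\cE$. For $i'>i$ we have $(x_{i'},y)\in P_{2i-1}$, so $b_{i'}\ne b_i$. Similarly the $c_j$ are distinct. This proves (1).

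For (2), let $\limsup_n\zeta_n(A)>0$ and apply (1) to $\cE=\alpha^{-1}(A)$. The sets $B=\{\alpha(x_i,y)\}_i$ and $C=\{\alpha(y,z_j)\}_j$ are infinite, and $\alpha(x_i,y)\alpha(y,z_j)=\alpha(x_i,z_j)\in A$ for all $i,j$.
\end{proof}

\section{Cocycles and product sets: applications and examples}\label{sec:example}

\subsection{Random walks and stationary graphs}

Let $S$ be an aperiodic pmp automorphism of $(X,\mu)$, and let $J_n\subset\ZZ$ be finite intervals with $|J_n|\to\infty$. The functions
\begin{equation}\label{eq:Z}
\omega_n(x,S^jx)=|J_n|^{-1}1_{J_n}(j)
\end{equation}
form a two-sided F\o lner family on the orbit relation of $S$. Indeed, the sums in Definition \ref{defn:folner}(1) equal $1$, and for $x'=S^lx$ the sum in (2) is at most $4|l|/|J_n|$.

\begin{proof}[Proof of Theorem \ref{thm:walk}]
Fix $0<\delta<\limsup_n\kappa^{*n}(A)$. We first pass from single times to intervals of times. There are $d\ge1$, $p\in(0,1)$ and a probability measure $\kappa'$ with $\kappa^{*d}=(1-p)\delta_e+p\kappa'$. By the binomial expansion, $\|\kappa^{*(q+1)d}-\kappa^{*qd}\|_1$ is at most the $\ell^1$-distance between the binomial distributions with parameters $(q+1,p)$ and $(q,p)$. This distance tends to $0$. Hence the non-increasing sequence $\epsilon_j=\|\kappa^{*(j+d)}-\kappa^{*j}\|_1$ tends to $0$.

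Choose $j_n\to\infty$ with $\kappa^{*j_n}(A)\ge\delta$ and $n\epsilon_{j_n}\le\delta/2$. Then $\kappa^{*(j_n+qd)}(A)\ge\delta/2$ for $0\le q<n$. With $J_n=[j_n,j_n+nd)\cap\ZZ$, the measures
$$\zeta_n=\frac1{|J_n|}\sum_{j\in J_n}\kappa^{*j}$$
therefore satisfy $\zeta_n(A)\ge\delta/(2d)$. The random walk is an irreducible Markov chain with an infinite invariant measure, namely counting measure. So it is transient or null recurrent, and $\zeta_n(g)\to0$ for each $g$.

Let $(X,\mu)=(\Gamma^\ZZ,\kappa^\ZZ)$ with the shift $(Sx)_i=x_{i+1}$. Since $\kappa$ is not a point mass, $S$ is aperiodic off a null set. Let $\alpha$ be the cocycle with $\alpha(x,S^jx)=x_1\cdots x_j$ for $j\ge1$. It carries the family \eqref{eq:Z} to $\{\zeta_n\}$, so Theorem \ref{thm:general}(2) applies.
\end{proof}

The first part of Theorem \ref{thm:general} has a consequence of its own for $\ZZ$.

\begin{cor}
Consider a random graph on $\ZZ$ with translation-invariant law, and let $p_j$ be the probability that $0$ and $j$ are adjacent. If $\limsup_n\frac1n\sum_{j=1}^np_j>0$, then with positive probability the graph contains a complete bipartite subgraph with both parts infinite.
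\end{cor}

\begin{proof}
Let $S$ be the product of the shift on graphs with an irrational rotation. Apply Theorem \ref{thm:general}(1) to the family \eqref{eq:Z} with $J_n=\{1,\dots,n\}$, the cocycle $\alpha(x,S^jx)=j$, and the set $\cE$ of pairs $(x,S^jx)$ for which $0$ and $j$ are adjacent in the graph of $x$.
\end{proof}

\subsection{Hyperbolic groups and rank one lattices}

Let $\Gamma$ and $H$ be as in Theorem \ref{thm:hyp}, and write $(\cdot|\cdot)$ for the Gromov product at $o$ on $H\cup\partial H$. We use the following standard facts. There are constants $v>0$ and $K\ge1$ and a quasi-invariant probability measure $\nu$ on $\partial H$ such that:
\begin{enumerate}
\item[(H1)] $(p|p'')\ge\min\{(p|p'),(p'|p'')\}-K$ for all $p,p',p''\in H\cup\partial H$;
\item[(H2)] the cocycle $\sigma(g,\xi)=\log\frac{d\nu\circ g}{d\nu}(\xi)$ satisfies $\big|\sigma(g,\xi)-v\big(2(g^{-1}o|\xi)-|g|\big)\big|\le K$ a.e.;
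\item[(H3)] $K^{-1}e^{-vs}\le\nu\{\eta:~(\xi|\eta)\ge s\}\le Ke^{-vs}$ for all $\xi\in\partial H$ and $s\ge0$;
\item[(H4)] for each $g\in\Gamma$ there is $\xi_g\in\partial H$ with $(go|\xi_g)\ge|g|-K$;
\item[(H5)] $|\Gamma_r|\ge K^{-1}e^{vr}$ for all $r\ge0$.
\end{enumerate}
For (H1) see \cite[Chapter III.H]{BH}. For (H4), take a suitable endpoint of the $g$-translate of a fixed bi-infinite geodesic. In the cocompact case $\nu$ is a Patterson--Sullivan measure, and (H2), (H3) and (H5) are due to Coornaert \cite{Co}. In the symmetric space case $\nu$ is the visual measure at $o$, and (H5) follows from lattice point counting \cite{EM}.

Below, implied constants do not depend on group elements, points or radii.

\subsubsection{The equivalence relation and the cocycle}

Let $\Gamma$ act on $\partial H\times\RR\times[0,1]^\Gamma$ by
$$g(\xi,t,w)=(g\xi,\ t-\sigma(g,\xi),\ gw),$$
where the last factor is the Bernoulli shift with Lebesgue marginals. This action preserves the product of $\nu$, $e^tdt$ and the Bernoulli measure. The Bernoulli factor makes it essentially free.

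Choose $s_0>0$ with $Ke^{-vs_0}\le(2K)^{-1}$, and let $N=2v(s_0+K)+K+1$. Let
$$X=\partial H\times[-N,N]\times[0,1]^\Gamma,$$
with $\mu$ the normalized restriction of the invariant measure. Let $\cR$ be the restriction of the orbit relation to $X$, which is pmp. Put $\alpha(gy,y)=g$ and $d_\cR(x,z)=|\alpha(x,z)|$.

\begin{lem}\label{lem:geom}
After discarding a null set, there are positive constants $K_1$, $c$ and $r_0$ such that:
\begin{enumerate}
\item $d_\cR(x,z)\le\max\{d_\cR(x,y),d_\cR(y,z)\}+K_1$ whenever $x,y,z$ are equivalent;
\item $|\{x:~d_\cR(x,y)\le r\}|\le K_1e^{vr/2}$ for all $y\in X$ and $r\ge0$;
\item $M(\alpha^{-1}(g))\ge ce^{-v|g|/2}$ whenever $|g|>r_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y\in X$ have boundary coordinate $\xi$, and let $G_y=\{g:~g^{-1}y\in X\}$. For $g\in G_y$ we have $|\sigma(g^{-1},\xi)|\le2N$, so (H2) gives
\begin{equation}\label{eq:horo}
(go|\xi)=|g|/2+O(1).
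\end{equation}
Let $x=g^{-1}y$ and $z=h^{-1}y$ with $g,h\in G_y$. By (H1) and \eqref{eq:horo},
$$d_\cR(x,z)=|g^{-1}h|=|g|+|h|-2(go|ho)\le|g|+|h|-\min\{|g|,|h|\}+O(1).$$
This proves (1).

Fix an integer $k\ge0$. For $g\in G_y$ with $k-1<|g|\le k$, the set $Z_g=\{\eta:~(\xi_g|\eta)\ge k\}$ has measure at least $K^{-1}e^{-vk}$. If $\eta\in Z_g$, then $(go|\eta)\ge k-O(1)$, and hence $(\xi|\eta)\ge k/2-O(1)$ by \eqref{eq:horo}. By (H3), the union of these sets $Z_g$ has measure $O(e^{-vk/2})$. If two of them, $Z_g$ and $Z_h$, intersect, then $(go|ho)\ge k-O(1)$, and so $|g^{-1}h|=O(1)$. Since the action is proper, the sets $Z_g$ have bounded overlap. There are therefore $O(e^{vk/2})$ such elements $g$. Summing over $k\le r+1$ proves (2).

For (3), let $Z=\{\eta:~|g|/2\le(\xi_{g^{-1}}|\eta)<|g|/2+s_0\}$. By (H3) and the choice of $s_0$, we have $\nu(Z)\ge(2K)^{-1}e^{-v|g|/2}$. If $|g|>r_0:=2s_0+4K$, then (H4) and two applications of (H1) show that
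$$|g|/2-K\le(g^{-1}o|\eta)\le|g|/2+s_0+K\qquad\text{for all }\eta\in Z.$$
By (H2), $|\sigma(g,\eta)|\le N-1$ for a.e. $\eta\in Z$. So $g$ maps almost all of $Z\times[-1,1]\times[0,1]^\Gamma$ into $X$. Since $M(\alpha^{-1}(g))=\mu\{y\in X:~gy\in X\}$, this proves (3).
\end{proof}

\subsubsection{The weights, and the proof of Theorem \ref{thm:hyp}}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Choose $\epsilon>0$ with $e^{\epsilon K_1}\le2$. For equivalent points put $\rho(x,z)=e^{\epsilon d_\cR(x,z)}$ if $x\ne z$, and $\rho(x,x)=0$. By Lemma \ref{lem:geom}(1),
$$\rho(x,z)\le2\max\{\rho(x,y),\rho(y,z)\}.$$
Let $\bar\rho(x,z)$ be the infimum of $\sum_i\rho(x_i,x_{i+1})$ over finite chains from $x$ to $z$ in their class. This is a Borel function on $\cR$. Frink's lemma \cite{Fr} states that under the displayed inequality, $\bar\rho$ is a metric on each class with $\rho/4\le\bar\rho\le\rho$. Define the symmetric weights
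$$\omega_n(x,z)=e^{-vn/2}\max\big\{2-e^{-\epsilon n}\bar\rho(x,z),\ 0\big\}.$$

These vanish unless $d_\cR(x,z)\le n+\epsilon^{-1}\log8$. By Lemma \ref{lem:geom}(2), $\omega_n(x,\cdot)$ is supported on $O(e^{vn/2})$ points, so its sum is uniformly bounded. The same count and the triangle inequality for $\bar\rho$ give
$$\sum_z|\omega_n(x,z)-\omega_n(x',z)|=O\big(e^{-\epsilon n}\bar\rho(x,x')\big)\longrightarrow0.$$
Thus $\{\omega_n\}$ is a two-sided F\o lner family.

Let $\zeta_n$ be its image under $\alpha$. Since $M(\alpha^{-1}(g))\le1$, we have $\zeta_n(g)\le2e^{-vn/2}\to0$. On the other hand, $\omega_n\ge e^{-vn/2}$ wherever $d_\cR\le n$. By Lemma \ref{lem:geom}(3), $\zeta_n(g)\ge ce^{-vn}$ for $r_0<|g|\le n$. Taking $n=\lceil r\rceil$ and using (H5), we obtain
$$\zeta_n(A)\ge ce^{-vn}\big(|A\cap\Gamma_r|-|\Gamma_{r_0}|\big)\ge\frac{ce^{-v}}{K}\cdot\frac{|A\cap\Gamma_r|}{|\Gamma_r|}-o(1).$$
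So $\limsup_n\zeta_n(A)>0$, and Theorem \ref{thm:general}(2) applies.
\end{proof}

\subsection{The free group: three factors}

\begin{proof}[Proof of Proposition \ref{prop:sharp}(1)]
Let $\Gamma$ be free of rank $q\ge2$, and choose an integer $L$ with $(2q-1)^{-L}<\epsilon$. List the sets $u\langle w\rangle u'$, where $u,w,u'\in\Gamma$, as $W_1,W_2,\dots$. Since $|w^j|\ge|j|$ for $w\ne e$, each $|W_i\cap\Gamma_n|$ grows at most linearly in $n$. We can therefore choose integers $n_k$ with $n_{k+1}-n_k\to\infty$ and $|(W_1\cup\dots\cup W_k)\cap\Gamma_{n_k}|\le|\Gamma_{n_k}|/k$. Put
$$A=\bigcup_k\Big(\Gamma_{n_k}\setminus\big(\Gamma_{n_k-L}\cup W_1\cup\dots\cup W_k\big)\Big).$$
The upper density of $A$ is at least $1-(2q-1)^{-L}$, and $A\cap W_i$ is finite for each $i$.

Suppose $BDC\subset A$ with $B,D,C$ infinite. Choose sequences of distinct elements $b_i\in B$ and $c_j\in C$ such that $b_i^{-1}\to\eta$ and $c_j\to\xi$ for some boundary points $\eta,\xi$. For $g\in\Gamma$ let
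$$\beta(g)=\lim_j\big(|gc_j|-|c_j|\big)=|g|-2(g^{-1}|\xi).$$
Let $g,g'\in BD$. The numbers $|gc_j|$ and $|g'c_j|$ tend to infinity, differ by a bounded amount, and lie in $\bigcup_k(n_k-L,n_k]$. For large $j$ they must lie in the same interval, so $|\beta(g)-\beta(g')|\le L$. Thus $\beta$ is bounded on $BD$.

For $d\in D$ we have $|b_id|\to\infty$, so $(d^{-1}b_i^{-1}|\xi)\to\infty$. Hence $d\xi=\eta$. It follows that $D$ lies in one coset of the stabilizer of $\xi$, which is cyclic. The infinite set $b_1Dc_1$ is then contained in some $A\cap W_i$, a contradiction.
\end{proof}

\subsection{The lamplighter group: two factors}

\begin{proof}[Proof of Proposition \ref{prop:sharp}(2)]
Let $t$ generate $\ZZ$, let $a$ switch the lamp at the origin, and use the generators $t$ and $at$. Place the lamps on the edges of $\ZZ$. Each generator or its inverse moves the lamplighter across one edge, with or without switching the lamp on that edge.

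Consider words of length at most $n$ whose walk ends at $k\ge0$ and has range $[-i,k+j]$. Then $k+2i+2j\le n$, and these words represent at most $2^{k+i+j}$ elements. Counting negative $k$ by symmetry,
$$|\Gamma_n|\le2\sum_{i,j\ge0}2^{n+1-i-j}=16\cdot2^n.$$
The positive words of length $n$ in $t$ and $at$ represent $2^n$ distinct elements. Let $A$ consist of the elements represented by positive words whose length is a power of $2$. Its upper density is at least $1/16$.

The projection $\pi:\Gamma\to\ZZ$ is finite-to-one on $A$. If $BC\subset A$ with $B$ and $C$ infinite, then $\pi(B)$ and $\pi(C)$ are infinite, and $\pi(B)+\pi(C)$ consists of powers of $2$. Two distinct elements of $\pi(B)$ then give a non-zero integer which is a difference of two powers of $2$ in infinitely many ways. This is impossible.
\end{proof}

\end{document}
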